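\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\U}{\mathbb U}
\newcommand{\bbS}{\mathbb S}
\newcommand{\MM}{\mathcal M}
\newcommand{\bMM}{\overline{\mathcal M}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\GK}{\mathsf{GK}}
\newcommand{\HG}{\mathsf{HG}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\cut}{cut}

\begin{document}

\title[Cusp forms and the cohomology of moduli spaces of curves]{Cusp forms and exponential growth in the cohomology of moduli spaces of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

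\begin{abstract}
We construct classes in the compactly supported cohomology of $\MM_g$ by attaching weight zero classes to elliptic cusp forms of arbitrary weight. Combined with a construction in weight 13, this shows that $\dim H^{2g+k}_c(\MM_g)$ grows at least exponentially with $g$ for every $k\geq 0$, except possibly $k=1$ and $k=4$. This proves a conjecture of Payne and Willwacher. We also show that, for $g\geq 32$, the group $H^j(\MM_g)$ is nonzero for all $3g-3\leq j\leq 4g-6$, except possibly $j=4g-7$ and $j=4g-10$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The dimension $d_g$ of $W_0H^{2g}_c(\MM_g)$ is positive for $g=3$, $g=5$ and $g\geq 7$, and grows at least exponentially with $g$. This is a theorem of Chan, Galatius and Payne \cite{CGP1}, which rests on work of Willwacher \cite{Wil} and Brown \cite{Brown}. Payne and Willwacher \cite{PW1} expressed the weight 2 part of $H^\bullet_c(\MM_g)$ in terms of weight zero classes, and deduced exponential growth of $\dim H_c^{2g+k}(\MM_g)$ for nine further values of $k$. In this paper, we use weight zero classes to produce cohomology in infinitely many weights at once.

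Cohomology is taken with complex coefficients, and $H^d_c(\MM_g)^{p,q}$ denotes the part of Hodge type $(p,q)$ in $\gr^W_{p+q}H^d_c(\MM_g)$. Let
\[
\U:=\bigoplus_{n\geq 1,\ 2h+n\geq 3} W_0H^\bullet_c(\MM_{h,n})^{\bbS_n},
\]
and let $\U'$ be the sum of the terms with $(h,n)\neq(2,2)$. Say that an element of $W_0H^j_c(\MM_{h,n})$ has \emph{degree} $j$, has $n$ \emph{legs}, and has \emph{complexity} $h+n-1$. These three gradings extend additively to the free graded commutative algebra $\Sym(\U)$, in which signs are governed by the degree. We write $\Sym(\U)^j_{n,c}$ for the part of degree $j$ with $n$ legs and complexity $c$. Let $\cS_{w+1}$ be the space of cusp forms of weight $w+1$ for $\mathrm{SL}_2(\mathbb Z)$. It is nonzero exactly when $w\geq 11$ is odd and $w\neq 13$.

\begin{thm}\label{thm:cusp}
For every odd $w\geq 11$, every $g\geq 2$ and every $d$, there are injections
\begin{align}
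\cS_{w+1}\otimes \Sym(\U)^{d-2w}_{w-1,\,g-2}&\hookrightarrow H^d_c(\MM_g)^{w,0},\label{eq:inj1}\\
\cS_{w+1}\otimes \Sym(\U')^{d-2w-5}_{w-2,\,g-4}&\hookrightarrow H^d_c(\MM_g)^{w,0}.\label{eq:inj2}
\end{align}
\end{thm}

The first summand in \cite[Theorem~1.2]{PW1} comes from joining two weight zero classes by an edge that carries a $\psi$-class. Our second result says that this operation remains injective when one of the two classes is pulled back from weight 11.

\begin{thm}\label{thm:13}
For every $g$ and $d$, there is an injection
\[
\bigoplus_{\substack{g'+h=g,\ g'\geq 2,\ h\geq 1\\ a+b+3=d}} H^a_c(\MM_{g'})^{11,0}\otimes W_0H^b_c(\MM_{h,1})\hookrightarrow H^d_c(\MM_g)^{12,1}.
\]
\end{thm}

These theorems have the following consequences, which are proved in Section~\ref{sec:growth}.

\begin{cor}\label{cor:growth}
For every $k\geq 0$ other than $1$ and $4$, the dimension of $H_c^{2g+k}(\MM_g)$, or equivalently of $H^{4g-6-k}(\MM_g)$, grows at least exponentially with $g$. Moreover,
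\[
\dim H_c^{2g+k}(\MM_g)\geq\min\{d_{g-k-1},\,d_{g-k-2}\}\qquad\text{for all $k\geq 10$ and $g\geq k+5$.}
\]
\end{cor}

\begin{cor}\label{cor:range}
Let $g\geq 32$. Then $H^j(\MM_g)\neq 0$ for every $j$ with $3g-3\leq j\leq 4g-6$, except possibly $j=4g-7$ and $j=4g-10$.
\end{cor}

\noindent Since $H^j(\MM_g)=0$ for $j\geq 4g-5$ (see \cite[Section~1]{PW1}), Corollary~\ref{cor:range} decides in all but two degrees $j\geq 3g-3$ whether $H^j(\MM_g)$ vanishes.

\begin{rem}
Exponential growth was proved for $k=0$ in \cite{CGP1}, and for $k\in\{2,3,5,6,8,9,10,12,13\}$ in \cite{PW1}. Work in weight 11 \cite{PW2} and weight 15 \cite{CLPW2} extended this to all $k\leq 73$ other than $1$, $4$, $7$ and $71$. Payne and Willwacher conjectured that it holds for all but finitely many $k\geq 0$ \cite[Conjecture~1.3]{PW2}, and Corollary~\ref{cor:growth} proves this. The analog for $\mathcal A_g$ was proved in \cite{BCGP}, and sharpened to all $k\neq 1,3$ by Pal and Payne \cite{PP}. Corollary~\ref{cor:growth} also shows that the conjectured vanishing of $H^{4g-5-i}(\MM_g)$ for $g\gg0$ \cite{CFP,Kon} fails for every $i\geq 1$, except possibly $i=2$ and $i=5$.

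We do not settle the cases $k=1$ and $k=4$. It is asked in \cite{PW2} whether $H_c^{2g+1}(\MM_g)$ vanishes for all $g$. A positive answer would imply the conjectured vanishing of the first cohomology of Kontsevich's graph complex $\mathsf{GC}_2$. The group $H_c^{2g+4}(\MM_g)$ is nonzero for $g=3$ and $g=9$, but we know of no infinite family.
\end{rem}

\begin{rem}
For $w=11$ and $w=15$, injections similar to those in Theorem~\ref{thm:cusp} were constructed in \cite{PW2,CLPW2}, from tripods and classes pulled back from $\MM_h$. Those papers start from a description of the holomorphic $w$-forms on $\bMM_{g,n}$ for all $g$ and $n$, and \cite{CLPW3} gives such a description for $w\leq 18$. We avoid this step by observing that the contribution of genus one splits off for every $w$, using only information about genus two. The involution in Section~\ref{sec:involution} is the one from \cite[Section~6.2]{PW1}, which goes back to \cite{TW}. The resolution in Section~\ref{sec:13} is modeled on \cite[Section~5]{PW1}. A different graph complex for weight 13 is studied in \cite{CLPW2}.
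\end{rem}

\section{Preliminaries}

\subsection{Notation and conventions}
By a \emph{chain map} we mean a homogeneous linear map that either commutes or anticommutes with the differentials. Graphs are oriented by an ordering $\eps_1\wedge\dots\wedge\eps_m$ of their edges. Reordering multiplies by the sign of the permutation, and isomorphic oriented graphs are identified. Each term of a differential has one new edge, which is placed first.

A \emph{module} is a functor $M$ from finite sets, with all maps, to vector spaces. For $\emptyset\neq S\subset A$, let $A/S$ be obtained from $A$ by collapsing $S$ to a point. For $t\in A\smallsetminus S$ and $\eta\in M(A)$, we write $\eta|_{S\mapsto t}$ for the image of $\eta$ under the map $A\to A\smallsetminus S$ that sends $S$ to $t$ and fixes the other elements. We use the same notation for elements of $M(A')$ when this map factors through a quotient $A'$ of $A$.

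Let $\C^A$ have basis $\{dz_i:i\in A\}$, and let $\C^A_0$ be the subspace in which the coefficients sum to zero. We will use the modules
\[
C_m(A):=\textstyle\bigwedge^m\C^A\qquad\text{and}\qquad K_w(A):=\bigwedge^{w-1}\C^A_0\subset C_{w-1}(A).
\]

\subsection{The Getzler--Kapranov graph complex}
The complex $\GK_g$ is spanned by oriented stable graphs of genus $g$ with a class in $H^\bullet(\bMM_{g_v,n_v})$ at each vertex $v$. The degree of a generator is its number of edges plus the degrees of these classes. The differential $\delta$ is a sum over all ways of splitting a vertex or creating a loop at a vertex, with the classes pulled back along the gluing maps. Each term is divided by the order of the automorphism group of the corresponding one-edge graph. The part $\GK^{p,q}_g$ of total Hodge type $(p,q)$ computes $H^\bullet_c(\MM_g)^{p,q}$. See \cite[Section~2]{PW1}.

Let $G^{(h,n)}$ be the complex of connected graphs of genus $h$ with $n$ numbered legs, without loops, in which all vertices have valence at least 3. Legs are not counted as edges, and the differential splits vertices. Its cohomology is $W_0H_c^\bullet(\MM_{h,n})$ \cite{CGP1,CGP2}.

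\subsection{Cohomology of moduli spaces of stable curves}\label{sec:facts}
We use the following known results.
\begin{enumerate}
\item[(F1)] There are no holomorphic forms of positive degree on $\bMM_{0,n}$. For $w>0$, we have $H^{w,0}(\bMM_{1,A})\cong\cS_{w+1}\otimes K_w(A)$, where $f\otimes\eta$ corresponds to $f(\tau)\,d\tau\wedge\eta$. Restriction to the divisor where the points in $S$ lie on a rational tail is induced by $A\to A/S$ \cite[Section~3]{CLPW3}.
\item[(F2)] For odd $w$, the space $H^{w,0}(\bMM_{2,n})$ is spanned by pullbacks along forgetful maps to $\bMM_{2,w-3}$ \cite[Section~3]{CLPW3}.
\item[(F3)] For $1\leq p\leq 12$, we have $H^{p,0}(\bMM_{g,n})=0$ unless $(p,g)=(11,1)$. See \cite{CLP} or \cite[Theorem~1.1]{CLPW3}.
\item[(F4)] The space $H^{12,1}(\bMM_{g,n})$ is spanned by pushforwards of holomorphic 11-forms along the gluing maps of one-edge graphs \cite[Section~4]{CLPW1}.
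\item[(F5)] The space $H^2(\bMM_{g,n})$ is spanned by $\lambda$, the classes $\psi_i$, and the boundary classes \cite{AC}. In genus one, the relations among these are spanned by
\[
12\lambda-\delta_{irr}\qquad\text{and}\qquad\psi_i-\lambda-\textstyle\sum_{S\ni i}\delta_S.
\]
In genus zero we omit $\lambda$, and the relations have the basis
\[
E_{ij}:=\psi_i+\psi_j-\textstyle\sum_{i\in S,\ j\notin S}\delta_S,
\]
indexed by unordered pairs $i\neq j$ \cite[Section~3.6]{PW1}. Here $\delta_S$ is the class of the divisor where the points in $S$ lie on a rational tail.
\end{enumerate}

\section{Graph complexes with a special vertex}

\subsection{Splitting off the contribution of genus one}
For a module $M$, let $G(M)$ be spanned by oriented connected graphs with one \emph{special} vertex $*$, decorated by an element of $M(A)$, where $A$ is the set of half-edges at $*$. The other vertices are \emph{ordinary} and have valence at least 3. A graph with a loop at an ordinary vertex is set to zero. The degree is the number of edges. The differential splits ordinary vertices in all ways, and splits off from $*$ each subset $S\subset A$ with $|S|\geq 2$. The latter operation moves $S$ to a new ordinary vertex, joins this vertex to $*$, and applies $M(A)\to M(A/S)$ to the decoration. Complexes of this kind are studied in \cite{PW2,CLPW3}. We write $G(M)_c$ for the summand of graphs with first Betti number $c$.

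\begin{prop}\label{prop:split}
For odd $w$, the space $\cS_{w+1}\otimes H^{d-w}(G(K_w)_{g-1})$ is a direct summand of $H^d_c(\MM_g)^{w,0}$. For $w=11$ the two are isomorphic.
\end{prop}

\begin{proof}
Call $\sum_v g_v$ the vertex genus of a stable graph. Define
\[
\pi\colon\GK^{w,0}_g\to\cS_{w+1}\otimes G(K_w)_{g-1}
\]
to be the identification (F1) on generators of vertex genus one that have no loop at a vertex of genus zero, and to be zero on all other generators.

We claim that $\pi$ is a chain map. It suffices to show that $\pi\delta\Gamma=0$ for each generator $\Gamma$ of the second kind. Splitting a vertex preserves the vertex genus, and creating a loop lowers it by one. So we may assume that $\Gamma$ has vertex genus one or two. In the first case $\Gamma$ has a loop at a vertex of genus zero. Each term of $\delta\Gamma$ then has either such a loop or a double edge between two vertices of genus zero, and the latter gives an odd automorphism.

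In the second case, only the terms that create a loop matter. Creating a loop at a vertex of genus one gives a term killed by $\pi$. A vertex of genus two carries a holomorphic $w$-form, which by (F2) is a sum of pullbacks of forms of top degree on $\bMM_{2,w-3}$. The composition $\bMM_{1,n+2}\to\bMM_{2,n}\to\bMM_{2,w-3}$ has image in the boundary, so these forms pull back to zero. This proves the claim.

Let $D\subset\GK^{w,0}_g$ be spanned by the generators in which one vertex of genus one carries a $w$-form and all other vertices, of any genus, carry $1\in H^0$. It is a subcomplex by (F1). We show that $\pi|_D$ is a quasi-isomorphism, as in \cite[Section~3]{PW2}. Filter by the number of vertices. The associated graded differential creates loops at the vertices that carry $1$. Each such vertex has at most one loop, by symmetry. If its genus plus its number of loops is $h>0$, it contributes the acyclic two-term complex
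\[
(\text{genus $h$, no loop})\longrightarrow(\text{genus $h-1$, one loop}).
\]
The associated graded complex is a sum of coinvariants of tensor products of these local complexes. Hence only the graphs with $h=0$ at all such vertices survive, and $\pi|_D$ is a quasi-isomorphism. The first assertion follows. For $w=11$, we have $D=\GK^{11,0}_g$ by (F3).
\end{proof}

\subsection{Graphs as monomials}
For a finite set $N$ of ordinary vertices, consider the vector space with basis $N\sqcup\{*\}$. Let $\mathcal A_N$ be the free graded commutative algebra on odd symbols $e(x,y)$, symmetric and bilinear in the vectors $x,y$, and even symbols $\omega(x)$, linear in $x$, modulo the relations $e(v,v)=0$ for $v\in N$. A monomial is a graph. The factor $e(x,y)$ is an edge from $x$ to $y$. The factor $\omega(x)$ stands for the product $\eps\cdot dz_i$ of two odd elements, where $\eps$ is an edge from $*$ to $x$ and $i$ is a half-edge of $\eps$ at $*$. A loop with $dz$ on both half-edges vanishes by symmetry, so there are just two kinds of loops at $*$, namely
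\[
L:=e(*,*)\qquad\text{and}\qquad P:=\omega(*).
\]
Let $G^+_m\subset\bigoplus_n(\mathcal A_{\{1,\dots,n\}})_{\bbS_n}$ be spanned by the monomials with $m$ factors $\omega$ in which all ordinary vertices have valence at least 3. This is the version of $G(C_m)$ in which graphs may be disconnected. The connected graphs span the direct summand $G(C_m)$.

Let $u$ be a new ordinary vertex, and put $\sigma:=\sum_{v\in N}v$. For $x\in N\sqcup\{*\}$, let $\theta_x$ be the substitution $x\mapsto x+u$. For a vector $y$, let $\iota_y$ be the odd derivation that sends $\omega(x)$ to $e(x,y)$ and kills the symbols $e$.

\begin{lemma}
The differential on $G^+_m$ is induced by the map $\mathcal A_N\to\mathcal A_{N\sqcup\{u\}}$ given by
\begin{equation}\label{eq:delta}
\delta=\tfrac12\sum_{v\in N}e(v,u)\,\theta_v\;-\;e(\sigma+*,u)\;+\;e(*,u)\,\theta_*\;-\;\omega(u)\,\theta_*\iota_u .
\end{equation}
\end{lemma}

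\begin{proof}
The operator $e(v,u)\theta_v$ respects the relation $e(v,v)=0$, because $e(v,u)^2=0$. The first term splits each ordinary vertex in all ways. The third term splits off the subsets at $*$ that carry no $dz$. The fourth term splits off those that carry exactly one $dz$. Its sign arises because the new edge is moved past the old edge to be paired with $dz$. Subsets that carry more than one $dz$ contribute zero.

It remains to see that the terms with an ordinary vertex of valence less than 3 cancel. Those with a univalent vertex are cancelled by the second term. Those with a bivalent vertex subdivide an edge, and each edge is subdivided once from each end, with opposite orientations.
\end{proof}

Let $\HG_m\subset G(C_m)$ be the subcomplex spanned by the monomials in which $*$ does not occur, and put $\HG:=\bigoplus_m\HG_m$. We view $\omega(v)$ as a leg at $v$. Then a generator of $\HG$ is a disjoint union of connected graphs, each with at least one unlabeled leg. Hence
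\begin{equation}\label{eq:HG}
\HG\cong\Sym\Big(\bigoplus_{h,\ n\geq 1}\big(G^{(h,n)}\big)_{\bbS_n}\Big)\qquad\text{and}\qquad H(\HG)\cong\Sym(\U).
\end{equation}
A class in $\Sym(\U)^j_{m,c}$ is represented in $G(C_m)_c$ by graphs with $j+m$ edges.

\subsection{The involution}\label{sec:involution}
Let $\Xi$ be the substitution $*\mapsto-*-\sigma$. It is an involution of $\mathcal A_N$. It does not lower the valence of any ordinary vertex, so it acts on $G^+_m$.

\begin{lemma}\label{lem:Xi}
The conjugate $\tilde\delta:=\Xi\delta\Xi$ is given by
\[
\tilde\delta=\tfrac12\sum_{v\in N}e(v,u)\,\theta_v\;-\;e(\sigma+*,u)\;+\;e(*,u)\,\theta_*\;-\;\omega(u)\,\iota_u .
\]
Moreover, $\Xi\,\iota_*\,\Xi=-\iota_*-\iota_\sigma$.
\end{lemma}

\begin{proof}
On $\mathcal A_{N\sqcup\{u\}}$, the involution is $*\mapsto-*-\sigma-u$. Evaluating on basis vectors shows that conjugation by $\Xi$ fixes $\theta_v$ for $v\in N$, and interchanges $\theta_*$ with the inclusion $\mathcal A_N\subset\mathcal A_{N\sqcup\{u\}}$. Since $e(u,u)=0$, the involution interchanges $e(*,u)$ and $-e(\sigma+*,u)$. So the second and third terms of \eqref{eq:delta} are interchanged. Finally, $\Xi\iota_y\Xi=\iota_{\Xi y}$. Taking $y=u$ gives the last term of $\tilde\delta$, and taking $y=*$ gives the second assertion.
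\end{proof}

Define
\[
\rho\colon G(C_m)\to\HG_m\oplus L\cdot\HG_m
\]
by applying $\Xi$ and then discarding every monomial that is disconnected, or divisible by $P$, or divisible by $e(*,v)$ for some $v\in N$.

\begin{lemma}\label{lem:rho}
The map $\rho$ is a chain map, and it restricts to the identity on $\HG_m$. Here the differential on the target is determined by $\delta(LY)=-L\,\delta Y$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:Xi}, the ideal generated by $P$ and the elements $e(*,v)$ is preserved by $\tilde\delta$. Modulo this ideal, $\tilde\delta$ equals $\frac12\sum_v e(v,u)\theta_v-e(\sigma,u)-\omega(u)\iota_u$. This operator anticommutes with $L$, and agrees with $\delta$ on monomials in which $*$ does not occur. In particular it respects the decomposition into connected and disconnected graphs. Finally, $\Xi$ is the identity on $\HG_m$.
\end{proof}

The next lemma will be used in weight 13.

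\begin{lemma}\label{lem:Q}
The subspace $P\cdot G(C_0)$ is a subcomplex of $G(C_1)$. The map from $\HG_1=\bigoplus_hG^{(h,1)}$ to the quotient $Q:=G(C_1)/P\cdot G(C_0)$ is injective on cohomology.
\end{lemma}

\begin{proof}
For $\Gamma\in G(C_0)$, formula \eqref{eq:delta} gives $\delta(P\Gamma)=P\,\delta\Gamma$ and $\delta(L\Gamma)=-L\,\delta\Gamma$. This proves the first assertion. It also gives a decomposition of complexes $G(C_0)=G'\oplus LG'$, where $G'$ is spanned by the graphs without $L$. Write $G'=\C\oplus G'_1\oplus G'_{\geq2}$, according to the valence of $*$. Then $G'_1$ is a subcomplex. The component $G'_{\geq 2}\to G'_1$ of $\delta$ moves all half-edges at $*$ to a new vertex, and is an isomorphism. Hence $H(G(C_0))$ is spanned by $1$ and $L$.

Now suppose that $x\in\HG_1$ is a cocycle and $x=\delta y+P\Gamma$. Then $\delta\Gamma=0$, so $x$ is cohomologous in $G(C_1)$ to a linear combination of $P$ and $PL$. Both are killed by $\rho$. Thus $x=\rho(x)$ is exact in $\HG_1$.
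\end{proof}

\section{Classes of Hodge type $(w,0)$}

\begin{proof}[Proof of Theorem~\ref{thm:cusp}]
Contraction with the linear form $dz_i\mapsto 1$ is a map of modules $C_w\to K_w\subset C_{w-1}$. Up to sign, it acts on monomials as $\iota_*$. So we have chain maps
\[
G(C_w)\xrightarrow{\ \iota_*\ }G(K_w)\subset G(C_{w-1})\xrightarrow{\ \rho\ }\HG_{w-1}\oplus L\cdot\HG_{w-1}.
\]
By Proposition~\ref{prop:split}, it suffices to map the two spaces in the theorem to $H(G(C_w))$, in the correct degree and genus, so that the compositions with $\rho\iota_*$ are injective.

Let $Y\in\HG_{w-1}$. Since $\theta_*P=P+\omega(u)$ and $\iota_uP=e(*,u)$, Lemma~\ref{lem:Xi} gives
\[
\tilde\delta(PY)=P\,\delta Y+e(*,u)\,\omega(u)\,Y-\omega(u)\,e(*,u)\,Y=P\,\delta Y.
\]
Hence $Y\mapsto\Xi(PY)=-(P+\omega(\sigma))Y$ is a chain map $\HG_{w-1}\to G(C_w)$. Also $\Xi\iota_*\Xi(PY)=-(\iota_*+\iota_\sigma)(PY)$. Every term of this expression other than $-LY$ is divisible by $P$ or by some $e(*,v)$. Therefore
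\[
\rho\,\iota_*\,\Xi(PY)=-LY,
\]
and the composition is injective on cohomology. If $Y$ has degree $j$ and complexity $c$, then $PY$ has $j+w$ edges and first Betti number $c+1$. This gives $d=j+2w$ and $g=c+2$, and proves \eqref{eq:inj1}.

For \eqref{eq:inj2}, consider the graph of genus 2 with two legs
\begin{equation}\label{eq:zeta}
\zeta:=e(1,3)\,e(1,4)\,e(2,3)\,e(2,4)\,e(3,4)\,\omega(1)\,\omega(2).
\end{equation}
It is trivalent, hence a cocycle, and it has degree 5 and complexity 3. Disjoint union with $\zeta$ is a chain map $\HG_{w-2}\to\HG_w\subset G(C_w)$.

On $\HG$, the map $-\rho\iota_*$ is $\iota_\sigma$, followed by discarding graphs that have a component without legs. That is, it attaches the free end of a leg to a vertex in all possible ways. Write it as $\partial+\partial'$, where $\partial$ attaches each leg within its own component and $\partial'$ lowers the number of components by one. Then $\partial$ is a derivation and a chain map, so it induces a derivation of $\Sym(\U)$.

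Double edges vanish, and the transposition $(1\,2)$ permutes the edges of $\zeta$ evenly. So $\partial\zeta=\pm2\kappa$, where $\kappa$ is the complete graph on four vertices with one leg. This graph has no odd automorphism. It is not exact, since there is no simple graph with three vertices and five edges. So $\kappa$ is a nonzero class of even degree in $\U'$, and multiplication by $\kappa$ is injective on $\Sym(\U')$. It follows also that $\zeta$ is nonzero in $\U$.

Let $Y\in\Sym(\U')$ be nonzero, and let $Y_r\in\Sym^r(\U')$ be its nonzero component with $r$ maximal. The component of $-\rho\iota_*(\zeta Y)$ in $\Sym^{r+1}(\U)$ is
\[
\partial(\zeta Y_r)=\pm2\kappa Y_r-\zeta\,\partial Y_r.
\]
Its projection to $\Sym(\U')$ is $\pm2\kappa Y_r\neq0$. This proves injectivity. If $Y$ has degree $j$ and complexity $c$, then $\zeta Y$ has $j+5+w$ edges and first Betti number $c+3$. This gives $d=j+2w+5$ and $g=c+4$.
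\end{proof}

\section{Classes of Hodge type $(12,1)$}\label{sec:13}

In this section we prove Theorem~\ref{thm:13}. We fix a nonzero $f\in\cS_{12}$ and write $K:=K_{11}$, so that $H^{11,0}(\bMM_{1,A})=K(A)$. We first present $\GK^{12,1}_g$ by generators and relations. We then construct a map that separates the two classes to be joined, and show that it respects the relations up to coboundaries.

\subsection{A resolution}
By (F3), a generator of $\GK^{11,0}_g$ has one vertex $*$ of genus one that is decorated by $K$, and all its other vertices carry $1\in H^0$. Let $F$ be spanned by such generators, together with exactly one \emph{tag} of one of the following kinds:
\begin{itemize}
\item a symbol $\psi$ on a half-edge;
\item a symbol $\lambda$ on a vertex of positive genus;
\item a cross on an edge, which is then omitted from the orientation.
\end{itemize}
The differential on $F$ applies the differential of $\GK^{11,0}_g$ and carries the tag along. A tag $\lambda$ is placed in turn on each resulting vertex of positive genus. A graph with a crossed edge contributes two further terms, each with coefficient $-1$. In these the cross is removed, the edge is placed first in the orientation, and one of its two half-edges is tagged by $\psi$. The two parts of the differential anticommute, so $\delta^2=0$.

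Let $p\colon F\to\GK^{12,1}_g$ be the map that multiplies by the indicated class $\psi$ or $\lambda$, or contracts the crossed edge and pushes forward the decoration. It is a chain map, by the excess intersection formula for boundary strata \cite[Appendix~A]{GP}. By (F3), a generator of $\GK^{12,1}_g$ has either one vertex of type $(12,1)$, or one of type $(11,0)$ and one of type $(1,1)$. So $p$ is surjective, by (F4) and (F5).

The kernel $R$ of $p$ is spanned by stable graphs in which the vertex of type $(12,1)$ or $(1,1)$ is decorated by a relation, that is, by a formal combination of tagged classes that vanishes in cohomology. We call this the \emph{relation vertex}.

For $r\in\{1,2\}$, let $\cG_r$ be defined like $G(K)$, but with a second special vertex $s\neq *$, at which an unordered set of $r$ distinct half-edges is \emph{marked}. The differential also splits off from $s$ each subset $S$ with $|S|\geq2$. This term is zero if $S$ contains two marked half-edges. If $S$ contains one, the mark passes to the new edge.

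We define maps $\Phi\colon F\to\cG_2$ and $\Psi\colon R\to\cG_2$. Both vanish on graphs in which a vertex other than $*$ has positive genus. On the remaining graphs they are given as follows.
\begin{itemize}
\item The map $\Phi$ vanishes unless the tag is $\psi$. In that case it subdivides the tagged edge $\eps$ by the vertex $s$ and marks both half-edges at $s$. The orientation $\eps\wedge o$ becomes $\eps_1\wedge\eps_2\wedge o$, where $\eps_1$ contains the tagged half-edge.
\item The map $\Psi$ vanishes unless the relation vertex has genus zero. In that case this vertex becomes $s$, and the relation $E_{ij}$ is replaced by marks on $i$ and $j$.
\end{itemize}
The two ways of tagging an edge by $\psi$ have opposite images under $\Phi$, so $\Phi$ kills the extra terms in the differential of a crossed edge. The remaining terms of $\Phi\delta$ and $\delta\Phi$ correspond to one another, with opposite orientations. Hence $\Phi\delta=-\delta\Phi$.

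\subsection{Cutting at the second special vertex}
A \emph{branch} of a graph at a vertex is a connected component of the complement of that vertex. In particular, a loop at that vertex is a branch. Define
\[
\cut\colon\cG_2\to\cG_1\otimes G(C_1)
\]
as the sum over all ways of dividing the branches at $s$ into two parts, such that the first part contains $*$ and each part contains one marked half-edge. Each part receives a copy of $s$. In the second part this copy is the special vertex, and the marked half-edge $\ell$ gives the decoration $dz_\ell$. The orientations of the parts are chosen so that their product is the given one.

Next, we define $\phi\colon\cG_1\to G(K)$, which removes $s$.
\begin{itemize}
\item Suppose $s$ is univalent, and order its edge first. Erase $s$ and this edge. If the edge ended at an ordinary vertex with $n$ other half-edges, multiply by $n-2$. If it ended at $*$, in a half-edge $q$, replace the decoration $\eta$ by $\sum_{t}\eta|_{q\mapsto t}$, where $t$ runs over the other half-edges at $*$.
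\item Suppose $s$ is bivalent. Order its unmarked edge first, and contract this edge.
\item If $s$ has valence at least 3, then $\phi$ is zero.
\end{itemize}
With $Q$ as in Lemma~\ref{lem:Q}, let $\Theta\colon\cG_2\to G(K)\otimes Q$ be the map induced by $(\phi\otimes\mathrm{id})\circ\cut$.

\begin{lemma}\label{lem:Theta}
The map $\Theta$ is a chain map. It vanishes on every graph in which a marked half-edge belongs to a loop.
\end{lemma}

\begin{proof}
Splitting a vertex other than $s$ does not change the set of branches at $s$. Splitting off a subset $S$ from $s$ merges the branches that meet $S$. The divisions of the new graph therefore correspond to the divisions of the old graph in which $S$ lies in a single part. So $\cut$ is a chain map.

We check that $\phi\delta\Gamma=-\delta\phi\Gamma$, according to the valence $m$ of $s$ in $\Gamma\in\cG_1$.

Suppose $m\geq3$, and let $\Gamma'$ be obtained by making $s$ an ordinary vertex. Splitting off all half-edges from $s$ contributes $(m-2)\Gamma'$ to $\phi\delta\Gamma$. Splitting off all but one contributes $\Gamma'$ if the remaining half-edge is marked, and $-\Gamma'$ in each of the other $m-1$ cases. The total is zero.

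Suppose $m=2$. Splitting off both half-edges from $s$ gives a term with $n=2$, on which $\phi$ vanishes. The other terms of $\delta\Gamma$ correspond to those of $\delta\phi\Gamma$, with the first two edges interchanged.

Suppose $m=1$. Only splittings of the neighbor of $s$ need to be checked. Terms in which the edge from $s$ and just one other half-edge are split off have $n=2$, and are killed by $\phi$. If the neighbor is ordinary, a splitting of its other $n$ half-edges into sets of sizes $n_1,n_2\geq 2$ arises in two ways. The total coefficient is $(n_1-1)+(n_2-1)=n-2$, as required. If the neighbor is $*$, a set $T$ of at least two half-edges other than $q$ is split off either without $q$ or together with $q$. Let $q'$ be the new half-edge at $*$, and let $\eta'$ be the image of $\eta$ under collapsing $T$ to $q'$. The two contributions add up to
\[
\Big(\sum_{t\notin T}\eta'|_{q\mapsto t}+\eta'|_{q\mapsto q'}\Big)+(|T|-1)\,\eta'|_{q\mapsto q'}.
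\]
This is the image of $\sum_t\eta|_{q\mapsto t}$ under collapsing $T$, as required.

Finally, consider a loop with a marked half-edge. If it has two, there is no division. If it has one and lies in the first part, then $s$ has valence at least 3 in that part. If it lies in the second part, then that part is divisible by $P$.
\end{proof}

\subsection{Relations in genus one}
A relation of type $(12,1)$ on $\bMM_{1,A}$ has the form
\begin{equation}\label{eq:rel}
\lambda\,a+\sum_{i\in A}\psi_i\,a_i-\sum_{S\subset A,\ |S|\geq2}\delta_S\,a_S .
\end{equation}
Here $a,a_i\in K(A)$ and $a_S\in K(A/S)$, and $\delta_S\,a_S$ denotes the pushforward of $a_S$. We write $a_{\{i\}}=a_i$, and put
\[
\eta_{ij}:=\tfrac12\big(a_i+a_j-a_{\{i,j\}}\big)\in K(A/\{i,j\}).
\]

\begin{lemma}\label{lem:residue}
Suppose \eqref{eq:rel} vanishes in $H^{12,1}(\bMM_{1,A})$. Then, for all $\ell\in B\subset A$,
\[
\sum_{t\in A\smallsetminus B}\eta_{\ell t}|_{B\mapsto t}=0\quad\text{in }K(A\smallsetminus B).
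\]
\end{lemma}

\begin{proof}
Lift each $a_S$, and hence each $\eta_{ij}$, to $K(A)$. Let $\mathcal E\to\MM_{1,1}$ be the family whose fiber over $E$ is $E^A$ modulo translation. The preimage of $\MM_{1,1}$ in $\bMM_{1,A}$ maps properly and birationally onto $\mathcal E$, and the forms in $K(A)$ are pulled back from $\mathcal E$. On this preimage, $\lambda=0$ and $\psi_i=\sum_{S\ni i}\delta_S$. The divisor $\delta_S$ is contracted if $|S|\geq3$, and maps birationally to the diagonal $\Delta_{ij}$ if $S=\{i,j\}$. Pushing forward, we obtain
\begin{equation}\label{eq:diag}
\sum_{i<j}[\Delta_{ij}]\cdot\eta_{ij}=0\quad\text{in }H^{13}(\mathcal E).
\end{equation}

Let $V$ be the local system with fiber $H^1(E)$. The cohomology of the fibers of $\mathcal E$ is $\bigwedge^\bullet(V\otimes\C^A_0)$. For $\eta=y_1\wedge\dots\wedge y_m\in\bigwedge^m\C^A_0$ and $v\in V$, put $v\otimes\eta:=(v\otimes y_1)\wedge\dots\wedge(v\otimes y_m)$. Let $[f]\in H^1(\MM_{1,1},\Sym^{10}V)$ be the Eichler--Shimura class of $f$, which is nonzero. The class of $f\,d\tau\wedge\eta$ is the image of $[f]$ under $v^{10}\mapsto v\otimes\eta$. The restriction of $[\Delta_{ij}]$ to a fiber is $(\alpha\otimes y_{ij})\wedge(\beta\otimes y_{ij})$, where $\alpha,\beta$ is a symplectic basis of $V$ and $y_{ij}=dz_i-dz_j$.

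The left side of \eqref{eq:diag} therefore lies in the subspace $H^1(\MM_{1,1},\bigwedge^{12}(V\otimes\C^A_0))$ of $H^{13}(\mathcal E)$. It is the image of $[f]$ under the $\mathrm{SL}_2$-equivariant map
\[
v^{10}\longmapsto\sum_{i<j}(\alpha\otimes y_{ij})\wedge(\beta\otimes y_{ij})\wedge(v\otimes\eta_{ij}).
\]
Since $\Sym^{10}V$ is irreducible and the target is semisimple, this map is either zero or split injective. By \eqref{eq:diag}, it is zero. Taking $v=\alpha$ gives
\[
\sum_{i<j}(y_{ij}\wedge\eta_{ij})\otimes y_{ij}=0\quad\text{in }\textstyle\bigwedge^{11}\C^A\otimes\C^A.
\]
The coefficient of $dz_\ell$ in the second factor gives $\sum_{j\neq\ell}(dz_\ell-dz_j)\wedge\eta_{\ell j}=0$. Now collapse $B$ to a point $q$. The terms with $j\in B$ vanish, and we are left with
\[
\sum_{t\in A\smallsetminus B}(dz_q-dz_t)\wedge\eta_{\ell t}|_{B\mapsto t}=0.
\]
The coefficient of $dz_q$ is the required identity.
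\end{proof}

\begin{prop}\label{prop:homotopy}
For every $r\in R$, we have $\Theta(\Phi r+\Psi\delta r-\delta\Psi r)=0$.
\end{prop}

\begin{proof}
We may assume that $r$ is a single graph with relation vertex $v$. Suppose some vertex other than $v$ and $*$ has positive genus or a loop. Then each term of $\delta r$ has such a vertex or an odd automorphism, so all three terms vanish. They also vanish if $v$ has genus at least two, because each term of $\delta r$ then has a relation vertex of positive genus or a vertex other than $*$ of positive genus. Three cases remain.

\emph{Case 1: $v$ has genus zero.} Let the relation be $E_{ij}$. Split $v$ into two vertices joined by an edge with half-edges $q$ and $q'$. If $i$ and $j$ go to the same vertex, then $E_{ij}$ restricts to $E_{ij}$ at that vertex. If $i$ goes with $q$ and $j$ goes with $q'$, then it restricts to $E_{iq}+E_{q'j}$. So $\Psi\delta r$ consists of exactly those terms of $\delta\Psi r$ in which $s$ has valence at least 3. The two other terms of $\delta\Psi r$ split off all half-edges but $i$, or all but $j$. These are the images under $\Phi$ of the terms $\psi_i$ and $\psi_j$ of $E_{ij}$. Hence $\delta\Psi r=\Psi\delta r+\Phi r$.

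\emph{Case 2: $v$ has genus one and type $(1,1)$.} Then $\Phi r=\Psi r=0$. The only term of $\delta r$ that survives $\Psi$ creates a loop at $v$, with half-edges $t$ and $t'$. The relations in (F5) restrict to multiples of $E_{tt'}$ and of $E_{it}+E_{it'}-E_{tt'}$, respectively. Every term of $\Psi\delta r$ therefore has a marked half-edge on a loop, and is killed by $\Theta$, by Lemma~\ref{lem:Theta}.

\emph{Case 3: $v$ has genus one and type $(12,1)$.} Then $\Psi r=0$, and the relation has the form \eqref{eq:rel}. We have $\Phi r+\Psi\delta r=\sum_S\Gamma_S$, where $S$ runs over the nonempty subsets of $A$. In $\Gamma_S$, the vertex $s$ carries $S$ and one more half-edge $q$, whose edge leads to $*$ and is ordered first. The terms with $|S|=1$ come from $\Phi r$. Let $c^S_{ij}\in K(A/S)$ be the coefficient in $\Gamma_S$ of the marking $\{i,j\}\subset S\sqcup\{q\}$. We claim that
\begin{equation}\label{eq:c}
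c^S_{ij}=\eta_{ij}\qquad\text{and}\qquad c^S_{iq}=a_i-\sum_{j\in S\smallsetminus\{i\}}\eta_{ij}\qquad\text{in }K(A/S),
\end{equation}
for $i,j\in S$. For $|S|=1$ this is the definition of $\Phi$. For $|S|\geq2$, collect the terms of $\delta r$ whose tag lies at $s$. This gives
\[
\sum_{\{i,j\}}c^S_{ij}\,E_{ij}=\sum_{i\in S}\psi_i\,a_i+\psi_q\,a_S-\sum_{T\subsetneq S,\ |T|\geq2}\delta_T\,a_T.
\]
Comparing coefficients, we find $a_T=\sum_{i\in T,\,j\notin T}c^S_{ij}$ in $K(A/S)$ for every nonempty $T\subset S$. The cases $|T|\leq2$ give \eqref{eq:c}.

Now apply $\Theta$. A division of $\Gamma_S$ contributes only if $s$ has valence at most 2 in the first part. Let $B\subset S$ be the set of half-edges at $s$ in the second part. Then $B$ is the set of half-edges at $v$ of a union of branches of $r$ at $v$, and either $S=B$ or $S=B\cup\{t\}$ with $t\in A\smallsetminus B$. Conversely, every such pair $(B,S)$ occurs.

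Fix $B$ and the marked half-edge $\ell\in B$. All the corresponding terms have the same second tensor factor. Their first tensor factors have the same oriented underlying graph, obtained from $r$ by deleting the branches that make up $B$. By the definition of $\phi$, the set $S=B$ contributes the decoration $\sum_t c^B_{\ell q}|_{B\mapsto t}$, and the set $S=B\cup\{t\}$ contributes $c^S_{\ell t}-c^S_{\ell q}$. By \eqref{eq:c}, the total is
\[
\sum_{t\in A\smallsetminus B}\Big(c^B_{\ell q}+c^{B\cup\{t\}}_{\ell t}-c^{B\cup\{t\}}_{\ell q}\Big)\Big|_{B\mapsto t}=2\sum_{t\in A\smallsetminus B}\eta_{\ell t}|_{B\mapsto t}.
\]
This vanishes by Lemma~\ref{lem:residue}.
\end{proof}

\subsection{Joining two classes}

\begin{proof}[Proof of Theorem~\ref{thm:13}]
Define
\[
\mu\colon\bigoplus_{g'+h=g}\GK^{11,0}_{g'}\otimes G^{(h,1)}\to F
\]
as follows. For graphs $\Gamma$ and $x$, attach the leg of $x$ to a vertex of $\Gamma$, and sum over all vertices. The decoration is pulled back along the forgetful map. The new edge is ordered first, and its half-edge in $\Gamma$ is tagged by $\psi$. This is a chain map. Indeed, the only terms of $\delta\mu$ without a counterpart in $\mu\delta$ attach $x$ to the midpoint of an edge of $\Gamma$, and these cancel in pairs. We show that $p\mu$ is injective on cohomology.

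First we compute $\Theta\Phi\mu(\Gamma\otimes x)$. The vertex $s$ lies on the new edge, so there is exactly one division. Its second part is $x$, and its first part is $\Gamma$ with a univalent vertex $s$ attached. Attaching at an ordinary vertex $v$ contributes the factor $n_v-2$. Attaching at $*$ contributes the factor $n_*$, since the decoration does not involve the new half-edge. These factors sum to $2g'-2$. Hence
\[
\Theta\Phi\mu(\Gamma\otimes x)=\pm(2g'-2)\,\pi(\Gamma)\otimes x,
\]
where $\pi$ is the map from Proposition~\ref{prop:split}, and the sign depends only on the degrees. For $w=11$ the map $\pi$ is a quasi-isomorphism. By Lemma~\ref{lem:Q}, it follows that $\Theta\Phi\mu$ is injective on cohomology.

Now let $y$ be a cocycle such that $p\mu(y)$ is exact. Since $p$ is surjective, we can write $\mu(y)=\delta b+r$ with $b\in F$ and $r\in R$. Then $\delta r=0$, and Proposition~\ref{prop:homotopy} gives
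\[
\Theta\Phi\mu(y)=\Theta\Phi\delta b+\Theta\delta\Psi r.
\]
The right side is exact, so $y$ is exact.
\end{proof}

\section{Nonvanishing and exponential growth}\label{sec:growth}

We apply Theorem~\ref{thm:cusp} to products of the following nonzero elements of $\U$.
\[
\begin{array}{l|l|c|c|c}
\text{class}&\text{lies in}&\text{degree}&\text{legs}&\text{complexity}\\ \hline
T&W_0H^0_c(\MM_{0,3})&0&3&2\\
\zeta&W_0H^5_c(\MM_{2,2})&5&2&3\\
O_n\quad(n=5,9,13)&W_0H^n_c(\MM_{1,n})&n&n&n\\
x&W_0H^{2h}_c(\MM_{h,1})&2h&1&h
\end{array}
\]
Here $T$ is the class of a point and $\zeta$ is the class \eqref{eq:zeta}. For $n\geq3$, the $\bbS_n$-representation $W_0H^n_c(\MM_{1,n})$ is induced from the character of the dihedral group given by the sign of its action on the edges of an $n$-gon \cite[Theorem~1.2]{CGP2}. This character is trivial when $n\equiv1\pmod 4$, and we let $O_n$ be a nonzero invariant. Pullback from $\MM_h$ to $\MM_{h,1}$ is injective on compactly supported cohomology \cite[Section~1]{PW1}. So $x$ ranges over a space of dimension at least $d_h$.

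Consider products
\[
Y=Y_0\cdot T^{m-b}\cdot x_1\cdots x_b\qquad(0\leq b\leq m),
\]
where $x_i$ has genus $h_i$ and $Y_0$ is taken from the table below. These are nonzero, because $T$ and the $x_i$ have even degree and the factors of $Y_0$ are linearly independent. Put $c:=\sum_i(h_i-2)$. Theorem~\ref{thm:cusp} sends $\cS_{w+1}\otimes Y$ injectively to $H^{2g+k}_c(\MM_g)^{w,0}$, with the following values of $k$, $w$ and $g$. The parity of $m$ is chosen so that $w$ is odd.
\[
\begin{array}{c|c|l|c|l|l|l}
\text{row}&\text{map}&Y_0&m&k&w&g\\ \hline
1&\eqref{eq:inj2}&1&\text{odd}&2m+1&3m+2-2b&k+3+c\\
2&\eqref{eq:inj2}&O_5&\text{even}&2m+6&3m+7-2b&k+3+c\\
3&\eqref{eq:inj2}&O_5O_9&\text{odd}&2m+15&3m+16-2b&k+3+c\\
4&\eqref{eq:inj2}&O_5O_9O_{13}&\text{even}&2m+28&3m+29-2b&k+3+c\\
5&\eqref{eq:inj1}&O_5&\text{odd}&2m+3&3m+6-2b&k+4+c\\
6&\eqref{eq:inj1}&\zeta\,O_5&\text{odd}&2m+6&3m+8-2b&k+4+c
\end{array}
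\]

\begin{proof}[Proof of Corollary~\ref{cor:growth}]
Take $b=1$. Use row 2 with $m\geq2$, row 1 with $m\geq5$, row 6 with $m\geq3$, and row 5 with $m\geq5$. These give the progressions of difference 4 that start at $k=10$, $11$, $12$ and $13$, respectively. In each case $w=11$ or $w\geq15$, so $\cS_{w+1}\neq0$. The genus of $x_1$ is $g-k-1$ in rows 1 and 2, and $g-k-2$ in rows 5 and 6. Letting $x_1$ vary proves the stated bound, and hence exponential growth, for all $k\geq10$.

The group $H^{22}_c(\MM_9)^{11,0}$ is nonzero \cite[Section~1]{PW2}. Theorem~\ref{thm:13} therefore gives
\[
\dim H^{2g+7}_c(\MM_g)\geq d_{g-9}\qquad\text{for }g\geq 12,
\]
which settles $k=7$. The case $k=0$ is in \cite{CGP1}, and the cases $k\in\{2,3,5,6,8,9\}$ are in \cite[Corollary~1.4]{PW1}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:range}]
Let $g\geq32$. By Poincar\'e duality, we must show that $H^{2g+k}_c(\MM_g)\neq0$ for $0\leq k\leq g-3$ with $k\neq1,4$. For $k\leq9$, the results used in the previous proof give nonvanishing for all $g\geq17$. For $10\leq k\leq20$, the bound in Corollary~\ref{cor:growth} is positive.

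Suppose $k\geq21$. Since $h_i$ may be $3$, $5$, or any integer at least $7$, every $c\geq0$ is attained with $b\leq2$. Rows 1, 2 and 3 then cover all $g\geq k+3$ when $k$ is not divisible by 4. If $k$ is divisible by 4, then row 6 covers all $g\geq k+4$. In the remaining case $g=k+3$ we have $k\geq32$, and row 4 applies. In all these cases $m\geq2$ and $w\geq15$, so $Y$ is defined and $\cS_{w+1}\neq0$.
\end{proof}

\begin{rem}
Classes of type $(w,0)$ cannot extend Corollary~\ref{cor:range} below the middle degree. For $d>3g-3$, a stratum of $\bMM_g$ of codimension $d-w$ has dimension less than $w$, so $H^d_c(\MM_g)^{w,0}=0$.
\end{rem}

\end{document}
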